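\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bS}{\mathbf S}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bB}{\mathbf B}
\newcommand{\mS}{\mathbb S}
\newcommand{\mG}{\mathbb G}
\newcommand{\mD}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
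\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fv}{\mathfrak v}
\newcommand{\dif}{\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\allowdisplaybreaks

\begin{document}

\title{Quenched rough path limits for reversible Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an additive functional of an ergodic reversible Markov chain, together with its iterated sums, converges to a Brownian rough path from almost every starting point, in $p$-variation for every $p>2$. The only moment hypothesis is that the stationary second moment grows at most linearly. Earlier theorems of this kind average over the starting point or need additional information on the corrector. The proof splits the path exactly, at every scale, into a slow semimartingale and a bounded fast term. The fast term disappears from the path but survives in the iterated sums, where a quadratic corrector controls it. We deduce quenched diffusion approximations for fast--slow systems with no mixing rate, and the quenched rough path limit for ergodic random conductances on $\Z^d$ under the condition $\mathbb E\sum_z\omega(0,z)|z|^2<\infty$. We also obtain a quenched invariance principle for random conductances on every finitely generated torsion-free nilpotent group. It covers supercritical percolation clusters, and the limit is a Brownian motion on the associated Carnot group.
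\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and the problem}

A diffusion approximation replaces the rapidly varying input of a differential equation by a Brownian motion. Convergence of the input is not enough to justify this. One also needs the limit of its iterated integrals and a bound on its variation. Rough path theory shows that these data determine the limiting equation; see \cite{Ly,FV,FH}.

\smallskip
Let $(X_k)_{k\geq0}$ be a Markov chain on a measurable space $E$, with an ergodic reversible probability measure $\pi$. Each step produces an increment $\xi_{k+1}\in\R^d$: given the past $\mathcal F_k$, the pair $(X_{k+1},\xi_{k+1})$ has law $\widehat P(X_k,\cdot)$ for a fixed kernel $\widehat P$. The basic examples are $\xi_{k+1}=f(X_k)$ and the steps of a random walk among random conductances, with $X_k$ the environment seen from the walker. We write $\bP_x$ and $\bP_\pi$ for the laws started from $x$ and from $\pi$. Set
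\[
S_k:=\sum_{i=1}^k\xi_i,\qquad S_{j,k}:=S_k-S_j,\qquad
\mS_{j,k}:=\sum_{j\leq i<k}S_{j,i}\otimes\xi_{i+1},
\]
and consider $\bS:=(S,\mS)$ on the diffusive scale:
\begin{equation}\label{eq:scaled}
\bS^n_{s,t}:=\Big(\frac1{\sqrt n}S_{\lfloor ns\rfloor,\lfloor nt\rfloor},\ \frac1n\mS_{\lfloor ns\rfloor,\lfloor nt\rfloor}\Big).
\end{equation}

Under $\bP_\pi$, the first component converges to a Brownian motion by the theorem of Kipnis and Varadhan \cite{KV}; see also \cite{DFGW}. Deuschel, Orenshtein and Perkowski \cite{DOP} lifted this theory to rough paths, for stationary Markov processes and for random conductances under the annealed law. Rough path limits are also known for independent increments \cite{BFH}, periodic graphs \cite{LS,IKN} and chaotic dynamics \cite{KM}.

\smallskip
The \emph{quenched} problem asks whether \eqref{eq:scaled} converges under $\bP_x$ for $\pi$-almost every $x$. This is the relevant question when $x$ is a frozen medium. The best result known to us is due to B\"aumler, Berger, Orenshtein and Slowik \cite{BBOS}. It concerns random conductances on $\Z^d$ and assumes that the corrector comes from a stationary potential with more than two moments. Such a potential need not exist in an ergodic medium. In the plane it is not expected to exist even for independent, uniformly elliptic conductances.

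The published quenched results for the first component alone also require extra hypotheses. These are a logarithmic strengthening of the spectral condition \cite{CP} or, for conductances, a restriction on the dimension \cite{Bi}, higher moments \cite{ADS,BS,BCKW}, or independence \cite{SS,BB,MP}. We therefore cannot start from them, and we treat the two components together.

\smallskip
Two difficulties are specific to the rough path problem. First, the error in the martingale approximation of $S$ cannot be discarded, since it contributes to $\mS$ at leading order. Second, a bound in $p$-variation with $p<3$ requires control of this error, and of the area it encloses, at \emph{every} scale below $\sqrt n$. Under $\bP_\pi$ this control comes from time reversal \cite{LZ,DOP}, which is lost under $\bP_x$. Our aim is to solve the quenched problem assuming only that $\E_\pi|S_n|^2=O(n)$.

\subsection{Exact decomposition and the limiting rough path}

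Our decomposition resembles that of Li, Xie, Yang and Zhang \cite{LXYZ}, who study fluctuations in the Smoluchowski--Kramers approximation. They use a linear Poisson corrector to split the fluctuation exactly into a slow process and a persistent fast term. They then treat expressions quadratic in the fast variable by a second corrector, a device we adopt, and keep the cross-variations until the final averaging. Related uses of a fast coboundary appear in \cite{FGL,KM}.

In \cite{LXYZ} both correctors are explicit. Here the Poisson equation need not have a solution. We replace it, at each dyadic scale $r$, by a minimization problem under the constraint $|m_r|\leq r$. This gives
\begin{equation}\label{eq:dec1}
S_k=Y^r_k+U^r_k-U^r_0,\qquad U^r_k:=m_r(X_k),
\end{equation}
where the slow part $Y^r$ has a drift of order $1/r$. Inserting \eqref{eq:dec1} into $\mS$ produces integrals against $Y^r$, cross-variations, boundary terms and the area enclosed by $U^r$. The area is handled by a quadratic corrector bounded by $r^2$. The main estimate is that \emph{the defects of all these correctors are summable over $r$}. A single integrable function then controls every scale, and the ergodic theorem applies to it.

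\smallskip
We shall prove that, for $\pi$-almost every $x$,
\begin{equation}\label{eq:limit}
\bS^n\Longrightarrow\bB^{\Sigma,\Lambda},\qquad
\bB^{\Sigma,\Lambda}_{s,t}:=\Big(B_t-B_s,\ \int_s^t(B_u-B_s)\otimes\dif B_u+(t-s)\Lambda\Big)
\end{equation}
under $\bP_x$. Here $B$ is a Brownian motion with covariance $\Sigma$, the integral is It\^o's, and the matrix $\Lambda$ records the effect of the fast term. This has three consequences.

\begin{enumerate}[{\it (i)}]
\item Equations driven by $S$ homogenize from almost every initial state of the fast process, with a noise-induced drift given by $\Lambda$. No mixing rate or irreducibility is needed.

\smallskip
\item The quenched rough path limit for random conductances holds in every dimension, with long jumps and vanishing conductances allowed, and with no hypothesis on the corrector.

\smallskip
\item The quenched invariance principle extends to nilpotent groups, where the iterated sums are coordinates of the walk. Limit theorems there were known for independent steps and for periodic weights \cite{Ra,IKN}. We treat ergodic weights, and in particular extend the theorem of \cite{SS,BB,MP} on percolation clusters of $\Z^d$ to these groups.
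\end{enumerate}

Several tools below are borrowed. Constrained Dirichlet problems are classical \cite{KS}. The weight in our minimization problem corresponds to a time change, as in \cite{BM,BCKW}. Bounding variation by counting oscillations goes back to \cite{Le,PX,Bo}; see \cite{KZ} for iterated martingale sums and \cite{ALP} for crossings of reversible chains.

\subsection{Notation and organization}

Let $P(x,\dif y)$ be the transition kernel of $X$, and let $Q(\dif x,\dif y):=\pi(\dif x)P(x,\dif y)$. Vectors and matrices carry the Euclidean norm $|\cdot|$, and $A^*$ is the transpose of $A$. A \emph{field} is a measurable function $F$ on $E\times E$ with values in a Euclidean space. It is \emph{antisymmetric} if $F(y,x)=-F(x,y)$. We write $\|F\|$ for the norm in $L^2(Q)$, $\|\cdot\|_1$ for the norm in $L^1(\pi)$, and
\[
\cD F(x):=\int_EF(x,y)P(x,\dif y),\qquad F[k]:=F(X_k,X_{k+1}).
\]
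For a function $v$ on $E$, put
\[
\nabla v(x,y):=v(y)-v(x),\qquad \bar v(x,y):=\tfrac12\big(v(x)+v(y)\big).
\]
For a sequence $A$, put $\Delta A_k:=A_{k+1}-A_k$ and $A_{s,t}:=A_t-A_s$. The scale $r$ always belongs to $\mD:=\{2^j:j\in\Z\}$.

A rough path is a c\`adl\`ag pair $\bZ=(Z,Z^{(2)})$ satisfying Chen's relation $Z^{(2)}_{s,t}=Z^{(2)}_{s,u}+Z^{(2)}_{u,t}+Z_{s,u}\otimes Z_{u,t}$. We set
\[
|\bZ_{s,t}|:=|Z_{s,t}|\vee|Z^{(2)}_{s,t}|^{1/2},\qquad
\|\bZ\|_{p,T}^p:=\sup\sum_i|\bZ_{t_i,t_{i+1}}|^p,
\]
with the supremum over partitions of $[0,T]$. Chen's relation gives $|\bZ_{s,t}|\leq|\bZ_{s,u}|+|\bZ_{u,t}|$.

Only countably many null sets of $\pi$ or $Q$ and countably many integrable functions occur in each proof. By stationarity, for almost every $x$ the chain avoids these sets $\bP_x$-almost surely, and these functions are $\bP_x$-integrable at all times. We use this without further comment.

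\smallskip
The results are stated in Section~\ref{sec:result}. Section~\ref{sec:dec} constructs the correctors. Section~\ref{sec:limit} identifies the limit, and Section~\ref{sec:var} bounds the oscillations. The main theorem and its applications are proved in Section~\ref{sec:proof}.

\section{Assumptions and main results}\label{sec:result}

We work under two assumptions.

\medskip\noindent
{\bf(A1)} The measure $Q$ is symmetric, and every bounded $v$ with $Pv=v$ $\pi$-a.e.\ is $\pi$-a.e.\ constant.

\smallskip\noindent
{\bf(A2)} We have $\E_\pi|\xi_1|^2<\infty$. There is $C<\infty$ such that the drift $b(x):=\E_x\xi_1$ satisfies
\[
\Big|\int_Eb\,v\,\dif\pi\Big|\leq C\|\nabla v\|\qquad\text{for all bounded }v:E\to\R.
\]

\begin{remark}
This is the Kipnis--Varadhan condition. Under {\bf(A1)} it is equivalent to $\E_\pi|S_n|^2=O(n)$. Indeed, $S_n-\sum_{k<n}b(X_k)$ is a martingale with stationary increments, and the equivalence for $\sum_{k<n}b(X_k)$ is the spectral computation in \cite{KV}.
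\end{remark}

\subsection{The two effective matrices}

By the symmetry of $Q$, every antisymmetric $F\in L^2(Q)$ and every bounded $v$ satisfy
\begin{equation}\label{eq:ibp}
\int v\cdot\cD F\,\dif\pi=-\frac12\int\nabla v\cdot F\,\dif Q.
\end{equation}
Let $\mathcal G$ be the closure in $L^2(Q)$ of the gradients of bounded real functions. By {\bf(A2)} and the Riesz theorem, there is a unique $H\in\mathcal G^d$ such that
\begin{equation}\label{eq:H}
\int b\,v\,\dif\pi=\frac12\int H\,\nabla v\,\dif Q\qquad\text{for all bounded }v.
\end{equation}
The field $H$ is antisymmetric, and $\cD H=-b$ by \eqref{eq:ibp}. Hence
\[
D_{k+1}:=\xi_{k+1}+H[k]
\]
are martingale differences. Define
\begin{equation}\label{eq:matrices}
\Sigma:=\E_\pi\big(D_1\otimes D_1\big),\qquad
\Lambda:=\E_\pi\Big(D_1\otimes H[0]-\frac12H[0]\otimes H[0]\Big).
\end{equation}
Expanding $\xi_1=D_1-H[0]$ gives
\begin{equation}\label{eq:GK}
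\Sigma=\E_\pi(\xi_1\otimes\xi_1)+\Lambda+\Lambda^*.
\end{equation}

\subsection{Main theorem}

\begin{definition}\label{def:conv}
Let $\bZ$ be a continuous random rough path. We say that $\bZ^n$ converges to $\bZ$ as a rough path if
\begin{enumerate}[(a)]
\item $\bZ^n_{0,\cdot}\Rightarrow\bZ_{0,\cdot}$ in the Skorokhod space, and
\item the sequence $\|\bZ^n\|_{p,T}$ is tight for all $p>2$ and $T>0$.
\end{enumerate}
\end{definition}

By interpolation, (a) and (b) give convergence in law in the $p$-variation Skorokhod topology for every $p\in(2,3)$; see \cite{FZ,DOP}.

For $\lambda>0$, let $\cN_{\lambda,N}(\bS)$ be the largest $m$ for which there are integers $0\leq s_1<t_1\leq s_2<\dots\leq s_m<t_m\leq N$ with $|\bS_{s_i,t_i}|>\lambda$ for all $i$.

\begin{theorem}\label{thm:main}
Assume {\bf(A1)} and {\bf(A2)}. For $\pi$-almost every $x$, the sequence $\bS^n$ converges under $\bP_x$ to $\bB^{\Sigma,\Lambda}$ as a rough path.

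Moreover, there are $0\leq\Theta\in L^1(\pi)$ and an absolute constant $C$ such that, for $\pi$-almost every $x$,
\begin{equation}\label{eq:count}
\lambda^2\,\E_x\cN_{\lambda,N}(\bS)\leq C\Big(\sum_{k<N}P^k\Theta(x)+\lambda^2\Big)\qquad\text{for all }\lambda>0,\ N\geq1.
\end{equation}
\end{theorem}

\begin{remark}[The path does not determine the area]
Let $X_k$ be independent symmetric signs. The choices $\xi_k=(X_k,X_k)$ and $\xi_k=(X_k,X_{k-1})$ give paths at distance at most $2$ from each other. The first has $\Lambda=0$. The second has $\Lambda_{12}=1$ and $\Lambda_{21}=0$, so its L\'evy area acquires a drift.
\end{remark}

\begin{corollary}[Fast--slow systems]\label{cor:slow}
Let $\sigma_1,\dots,\sigma_d\in C_b^3(\R^m;\R^m)$, and fix $z_0\in\R^m$.

\noindent(i) Assume {\bf(A1)} and {\bf(A2)}. Let $z^n_0=z_0$ and $z^n_{k+1}=z^n_k+n^{-1/2}\sum_i\sigma_i(z^n_k)\xi^i_{k+1}$. For $\pi$-almost every $x$, the process $z^n_{\lfloor nt\rfloor}$ converges in law under $\bP_x$ to the solution of
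\begin{equation}\label{eq:sde}
\dif z_t=\sum_i\sigma_i(z_t)\,\dif B^i_t+\sum_{i,j}\Lambda_{ij}\big((\sigma_i\cdot\nabla)\sigma_j\big)(z_t)\,\dif t.
\end{equation}

\noindent(ii) Let $(X_t)_{t\geq0}$ be a progressively measurable Markov process with invariant law $\pi$. Suppose that its semigroup on $L^2(\pi)$ is $\mathrm e^{t\cL}$, where $\cL$ is self-adjoint and its kernel consists of the constants. Let $f_1,\dots,f_d$ belong to the domain of $(-\cL)^{-1/2}$, and put $\Sigma_{ij}:=2\langle(-\cL)^{-1/2}f_i,(-\cL)^{-1/2}f_j\rangle_\pi$. For $\pi$-almost every $x$, the path $n^{-1/2}\int_0^{nt}f(X_s)\dif s$ with its iterated integrals converges under $\bP_x$ to $\bB^{\Sigma,\Sigma/2}$ as a rough path. Consequently, the solutions of $\dot z=\sqrt n\sum_i\sigma_i(z)f_i(X_{nt})$ converge in law to the solution of $\dif z=\sum_i\sigma_i(z)\circ\dif B^i$.
\end{corollary}

\subsection{Random conductances on $\Z^d$ and on nilpotent groups}

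Let $\mG$ be a nontrivial finitely generated torsion-free nilpotent group, with identity $e$. By Malcev's theorem it is a lattice in a simply connected nilpotent Lie group. We identify that group with its Lie algebra $\fg\simeq\R^d$, equipped with the Baker--Campbell--Hausdorff product $*$. In particular $g^{-1}=-g$.

Let $\fg=\fg_1\supset\fg_2\supset\cdots$ be the lower central series, and choose splittings $\fg_j=\fv_j\oplus\fg_{j+1}$. Let $\Pi$ be the projection onto $\fv_1$ along $\fg_2$, and let $\delta_\eps$ act on $\fv_j$ as multiplication by $\eps^j$. Since $[\fg_i,\fg_j]\subset\fg_{i+j}$, the expressions
\[
z*_\eps y:=\delta_\eps\big(\delta_\eps^{-1}z*\delta_\eps^{-1}y\big),\qquad
L^\eps(z)y:=\frac{\dif}{\dif s}\Big|_{s=0}z*_\eps(sy)
\]
are polynomials in $(\eps,z,y)$. The group $(\fg,*_0)$ is the Carnot group associated with $\mG$.

Let $\omega(g,h)=\omega(h,g)\geq0$ be random conductances on $\mG$, with $\omega(g,g)=0$ and with law $\mathbb P$. Put $(\tau_g\omega)(h,h'):=\omega(gh,gh')$ and $\mu(\omega):=\sum_g\omega(e,g)$.

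\medskip\noindent
{\bf(C)} The law $\mathbb P$ is invariant and ergodic under $(\tau_g)$, and $\mathbb E\sum_g\omega(e,g)|g|^2<\infty$. Almost surely, the edges of positive conductance form exactly one infinite cluster $\cC$.

\medskip
As $\mG$ is discrete in $\fg$, {\bf(C)} implies $\mathbb E\mu<\infty$. Let $W$ be the walk that starts at $e$ and jumps from $g$ to $h$ with probability $\omega(g,h)/\mu(\tau_g\omega)$. Set
\[
X_k:=\tau_{W_k}\omega,\qquad \xi_k:=W_{k-1}^{-1}W_k\in\fg,\qquad
\pi(\dif\omega):=\frac{\mu(\omega)\mathbf 1_{\{e\in\cC\}}}{\mathbb E[\mu\mathbf 1_{\{e\in\cC\}}]}\,\mathbb P(\dif\omega).
\]
When $\mG=\Z^d$, we have $S=W$.

\begin{theorem}\label{thm:rcm}
Assume {\bf(C)}. For $\mathbb P$-almost every $\omega$ with $e\in\cC$, the following statements hold under the law of the walk in $\omega$.

\noindent(i) The sequence $\bS^n$ converges to $\bB^{\Sigma,\Lambda}$ as a rough path, where
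\begin{equation}\label{eq:variational}
\ell\cdot\Sigma\ell=\inf_{v\ \mathrm{bounded}}\E_\pi\big(\ell\cdot\xi_1+\nabla v[0]\big)^2,\qquad
\Lambda=\frac12\big(\Sigma-\E_\pi(\xi_1\otimes\xi_1)\big).
\end{equation}
The same is true for the continuous-time walk with jump rates $\omega(g,h)$, with both matrices multiplied by $\mathbb E[\mu\mid e\in\cC]$.

\noindent(ii) The process $\delta_{1/\sqrt n}W_{\lfloor nt\rfloor}$ converges in law to the solution of
\begin{equation}\label{eq:carnot}
\dif z_t=L^0(z_t)\circ\dif(\Pi B_t),\qquad z_0=0.
\end{equation}

\noindent(iii) Fix a finite symmetric generating set $\mathcal S$ of $\mG$. The Brownian motion $\Pi B$ is nondegenerate on $\fv_1$ if $\mathbb E[1/\omega(e,s)]<\infty$ for all $s\in\mathcal S$. It is also nondegenerate if $\omega$ is supercritical Bernoulli bond percolation on the Cayley graph of $(\mG,\mathcal S)$.
\end{theorem}

Supercritical percolation satisfies {\bf(C)}, because the infinite cluster of an amenable Cayley graph is unique.

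\section{Exact decomposition and preliminary estimates}\label{sec:dec}

Assumptions {\bf(A1)} and {\bf(A2)} are in force in Sections~\ref{sec:dec}--\ref{sec:var}. Both correctors come from the following substitute for the Poisson equation.

\begin{lemma}\label{lem:obstacle}
Let $F\in L^2(Q)$ be antisymmetric, $\rho>0$ and $0\leq\kappa\in L^1(\pi)$. The functional
\[
\cJ(w):=\frac12\|F+\nabla w\|^2+\int\kappa|w|^2\dif\pi
\]
has a minimizer $w$ on the set $\{|w|\leq\rho\}$. Put $\widetilde F:=F+\nabla w$ and $\nu:=\cD\widetilde F-\kappa w$. Then $\|\widetilde F\|\leq\|F\|$ and, for every bounded $w'$,
\begin{equation}\label{eq:EL}
w\cdot\nu=\rho|\nu|\quad\pi\text{-a.e.},\qquad
\cJ(w')\geq\cJ(w)-2\int\nu\cdot(w'-w)\,\dif\pi.
\end{equation}
If $\kappa=0$, then also
\begin{equation}\label{eq:defect}
\|\cD\widetilde F\|_1\leq\frac{\|F\|^2}{8\rho}.
\end{equation}
\end{lemma}

\begin{proof}
The constraint set is closed, bounded and convex in $L^2(\pi)$. The functional is convex and, by Fatou's lemma, lower semicontinuous. So a minimizer exists, and $\cJ(w)\leq\cJ(0)$ gives $\|\widetilde F\|\leq\|F\|$. For bounded $\phi$, formula \eqref{eq:ibp} yields
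\[
\cJ(w+\phi)=\cJ(w)-2\int\nu\cdot\phi\,\dif\pi+\frac12\|\nabla\phi\|^2+\int\kappa|\phi|^2\dif\pi.
\]
This proves the inequality in \eqref{eq:EL}. Now let $w'=\rho\nu/|\nu|$, with $0/0=0$. Take $\phi=t(w'-w)$ and let $t\downarrow0$. Minimality gives $\int(\rho|\nu|-w\cdot\nu)\dif\pi\leq0$. The integrand is nonnegative, so it vanishes. Finally, if $\kappa=0$,
\[
\rho\|\cD\widetilde F\|_1=\int w\cdot\cD\widetilde F\,\dif\pi
=-\frac12\int\nabla w\cdot(F+\nabla w)\,\dif Q\leq\frac18\|F\|^2.\qedhere
\]
\end{proof}

Let $\Gamma:=1+\cD|H|^2\in L^1(\pi)$. For $r\in\mD$, apply the lemma with
\[
F=H,\qquad\rho=r,\qquad\kappa=r^{-2}\Gamma.
\]
Denote the functional, the minimizer and the function $\nu$ by $\cJ_r$, $m_r$ and $\nu_r$. We call $m_r$ the \emph{linear corrector}. With $G_r:=H+\nabla m_r$, we have
\begin{equation}\label{eq:G}
\|G_r\|\leq\|H\|,\qquad\cD G_r=r^{-2}\Gamma m_r+\nu_r,\qquad m_r\cdot\cD G_r\geq0.
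\end{equation}
Two antisymmetric fields are built from $m_r$:
\[
F_r:=\bar m_r\otimes\nabla m_r,\qquad K_r:=\bar m_r\cdot G_r.
\]
The first describes the area enclosed by the fast term. The second will control the quadratic variation of the slow term.

\begin{lemma}\label{lem:sum}
We have
\begin{align}
\sum_{r\in\mD}\Big(r^{-2}\int\Gamma|m_r|^2\dif\pi+r\|\nu_r\|_1\Big)&\leq\|H\|^2,\label{eq:sum1}\\
\sum_{r\in\mD}r^{-2}\big(\|F_r\|^2+\|K_r\|^2\big)&\leq29\|H\|^2.\label{eq:sum2}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: Proof of \eqref{eq:sum1}.}
Let $j(r):=\cJ_r(m_r)$, so that $0\leq j(r)\leq\frac12\|H\|^2$. By definition,
\[
j(r)=\cJ_{2r}(m_r)+\frac34r^{-2}\int\Gamma|m_r|^2\dif\pi.
\]
Use \eqref{eq:EL} at scale $2r$ with $w'=m_r$. Since $\nu_{2r}\cdot m_{2r}=2r|\nu_{2r}|$ and $|m_r|\leq r$, it gives $\cJ_{2r}(m_r)\geq j(2r)+2r\|\nu_{2r}\|_1$. Therefore
\[
\frac34r^{-2}\int\Gamma|m_r|^2\dif\pi+2r\|\nu_{2r}\|_1\leq j(r)-j(2r).
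\]
The right-hand side telescopes, and \eqref{eq:sum1} follows.

\medskip\noindent
\emph{Step 2: Proof of \eqref{eq:sum2}.}
Write $m=m_r$, $\phi=|m|^2m$ and $q(x,y)=|m(x)|^2+|m(y)|^2$. The product rule gives $\nabla\phi=\frac12q\nabla m+2(\bar m\cdot\nabla m)\bar m$. As $|\bar m|^2\leq q/2$, we obtain
\[
\nabla\phi\cdot\nabla m\geq\tfrac12q|\nabla m|^2,\qquad|\nabla\phi|\leq\tfrac32q|\nabla m|.
\]
By \eqref{eq:G} we have $\phi\cdot\cD G_r\geq0$, so \eqref{eq:ibp} shows that $\int\nabla\phi\cdot(H+\nabla m)\dif Q\leq0$. Hence $\int q|\nabla m|^2\dif Q\leq3\int q|\nabla m||H|\dif Q$. The Cauchy--Schwarz inequality and the symmetry of $Q$ now give
\[
\int q|\nabla m|^2\dif Q\leq9\int q|H|^2\dif Q,\qquad
\int q|H|^2\dif Q\leq2\int\Gamma|m|^2\dif\pi.
\]
Since $|F_r|^2\leq\frac12q|\nabla m|^2$ and $|K_r|^2\leq q(|H|^2+|\nabla m|^2)$, it follows that $\|F_r\|^2+\|K_r\|^2\leq29\int\Gamma|m_r|^2\dif\pi$. We conclude by \eqref{eq:sum1}.
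\end{proof}

Next apply Lemma~\ref{lem:obstacle} to $F_r$ and to $K_r$, with $\rho=r^2$ and $\kappa=0$. This gives \emph{quadratic correctors} $w_r,w'_r$ and fields
\begin{equation}\label{eq:quad}
\widetilde F_r=F_r+\nabla w_r,\qquad\widetilde K_r=K_r+\nabla w'_r,\qquad|w_r|,|w_r'|\leq r^2.
\end{equation}
Define
\[
\Theta(x):=\E_x|\xi_1|^2+\Gamma(x)+\sum_{r\in\mD}\Big(r|\nu_r|+r^{-2}\cD|\widetilde F_r|^2+|\cD\widetilde F_r|+|\cD\widetilde K_r|\Big)(x),
\]
and put $\Theta_N:=\sum_{k<N}P^k\Theta$. By Lemmas~\ref{lem:obstacle} and \ref{lem:sum}, $\Theta\in L^1(\pi)$. By \eqref{eq:G},
\begin{equation}\label{eq:drift}
r|\cD G_r|\leq r^{-1}\Gamma|m_r|+r|\nu_r|\leq\Theta.
\end{equation}

Let $U^r$ and $Y^r$ be defined by \eqref{eq:dec1}. Then $Y_0^r=0$ and
\begin{equation}\label{eq:incr}
\Delta U^r_k=G_r[k]-H[k],\qquad\Delta Y^r_k=D_{k+1}-G_r[k],\qquad
\E_x(\Delta Y^r_k\mid\mathcal F_k)=-\cD G_r(X_k).
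\end{equation}

\begin{lemma}\label{lem:energy}
There is an absolute constant $C$ such that, for almost every $x$, all $r\in\mD$ and all $N\geq1$,
\begin{equation}\label{eq:energy}
\E_x\sum_{k<N}\Big(|\Delta Y^r_k|^2+|\Delta U^r_k|^2+r\big|\E_x(\Delta Y^r_k\mid\mathcal F_k)\big|\Big)\leq C\big(\Theta_N(x)+r^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $v:E\to\R^d$ be bounded. Expand the square of $H+\nabla v=G_r-\nabla(m_r-v)$, and use $\nabla u=2\bar u-2u(x)$ with $u=m_r-v$. This gives the pointwise bound
\begin{equation}\label{eq:square}
|G_r|^2\leq|H+\nabla v|^2+4\big(K_r-\bar v\cdot G_r\big)-4\big(m_r(x)-v(x)\big)\cdot G_r.
\end{equation}
Take $v=0$ and apply $\cD$. The last term is then nonpositive by \eqref{eq:G}, so
\[
\cD|G_r|^2\leq\Gamma+4\cD K_r\leq4\Theta-4(Pw'_r-w'_r).
\]
Applying $P^k$ and summing, we get $\E_x\sum_{k<N}|G_r[k]|^2\leq4\Theta_N(x)+8r^2$. Together with \eqref{eq:drift}, \eqref{eq:incr} and $\E_x|\xi_1|^2+\cD|H|^2(x)\leq\Theta(x)$, this proves the lemma.
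\end{proof}

We now decompose the iterated sums. Put
\[
J^r_t:=\sum_{k<t}\big(U^r_k\otimes\Delta Y^r_k-\Delta Y^r_k\otimes U^r_k\big),\qquad
A^r_t:=\sum_{k<t}F_r[k],
\]
\[
V^r_t:=\sum_{k<t}\Big(\Delta Y^r_k+\frac12\Delta U^r_k\Big)\otimes\Delta U^r_k.
\]

\begin{lemma}\label{lem:dec}
For every $r\in\mD$ and all integers $0\leq s\leq t$,
\begin{equation}\label{eq:dec2}
\mS_{s,t}=\sum_{s\leq k<t}Y^r_{s,k}\otimes\Delta Y^r_k+J^r_{s,t}+A^r_{s,t}-V^r_{s,t}+Y^r_{s,t}\otimes U^r_t-U^r_s\otimes S_{s,t}.
\end{equation}
\end{lemma}

\begin{proof}
We omit the superscript $r$ and sum over $s\leq k<t$. Since $S_{s,k}=Y_{s,k}+U_{s,k}$, the matrix $\mS_{s,t}$ is the sum of $\sum Y_{s,k}\otimes\Delta Y_k$ and the three terms
\begin{align*}
\sum U_{s,k}\otimes\Delta Y_k&=\sum U_k\otimes\Delta Y_k-U_s\otimes Y_{s,t},\\
\sum Y_{s,k}\otimes\Delta U_k&=Y_{s,t}\otimes U_t-\sum\Delta Y_k\otimes U_k-\sum\Delta Y_k\otimes\Delta U_k,\\
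\sum U_{s,k}\otimes\Delta U_k&=A_{s,t}-\frac12\sum\Delta U_k\otimes\Delta U_k-U_s\otimes U_{s,t}.
\end{align*}
The second line is summation by parts. The third uses $U_k=\bar m_r[k]-\frac12\Delta U_k$. Adding them gives \eqref{eq:dec2}.
\end{proof}

\section{Joint diffusion limit for the path and its iterated sums}\label{sec:limit}

Here we use the decomposition at the single scale $r\approx\sqrt n$. We first find the terms that vanish and then average the cross-variation. Throughout, $T$ is a positive integer.

\subsection{Estimates at the diffusive scale}

We use two ergodic theorems; see \cite{Kr}. By Hopf's theorem and {\bf(A1)},
\begin{equation}\label{eq:hopf}
\frac1N\sum_{k<N}P^kg\longrightarrow\int g\,\dif\pi\qquad\pi\text{-a.e., for every }g\in L^1(\pi).
\end{equation}
The chain $(X_k,\xi_k)$ is ergodic, since its bounded harmonic functions depend only on the first coordinate. So Birkhoff's theorem applies to integrable functions of $(X_k,X_{k+1},\xi_{k+1})$, and its conclusion holds $\bP_x$-almost surely for almost every $x$.

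We also need a standard variant of \eqref{eq:hopf}. If $g_r\geq0$, $\sup_{r\geq1}g_r\in L^1(\pi)$ and $g_r\to0$ a.e.\ as $r\to\infty$, then
\begin{equation}\label{eq:maker}
r^{-2}\sum_{k<Tr^2}P^kg_r\longrightarrow0\qquad\pi\text{-a.e.}
\end{equation}
Indeed, by \eqref{eq:hopf} the upper limit is at most $T\int\sup_{r\geq r_0}g_r\,\dif\pi$ for every $r_0$, and this tends to zero by dominated convergence.

\begin{lemma}\label{lem:small}
Let $(\Psi_r)_{r\geq1}$ be antisymmetric fields with $\sum_{r\geq1}r^{-2}\|\Psi_r\|^2<\infty$. Then, for almost every $x$,
\[
\lim_{r\to\infty}r^{-2}\,\E_x\max_{t\leq Tr^2}\Big|\sum_{k<t}\Psi_r[k]\Big|=0.
\]
\end{lemma}

\begin{proof}
Fix a rational $\eta>0$, and apply Lemma~\ref{lem:obstacle} to $\Psi_r$ with $\rho=\eta r^2$ and $\kappa=0$. The functions $g_r:=r^{-2}\cD|\widetilde\Psi_r|^2+|\cD\widetilde\Psi_r|$ satisfy $\sum_{r\geq1}\|g_r\|_1<\infty$. Hence $a_r:=r^{-2}\sum_{k<Tr^2}P^kg_r(x)\to0$ by \eqref{eq:maker}.

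The partial sums of $\Psi_r[k]$ and of $\widetilde\Psi_r[k]$ differ by at most $2\eta r^2$. Split the latter into a martingale and the sum of $\cD\widetilde\Psi_r(X_k)$. By Doob's inequality, the quantity in the statement is at most $2\eta+2\sqrt{a_r}+a_r$. Let $r\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{lemma}\label{lem:vanish}
For almost every $x$, as $r\to\infty$,
\begin{align}
r^{-2}\,\E_x\max_{t\leq Tr^2}\big(|A^r_t|+|U^r_t|^2\big)&\longrightarrow0,\label{eq:van1}\\
r^{-2}\,\E_x\sum_{k<Tr^2}\big(r|\cD G_r(X_k)|+|G_r[k]|^2\big)&\longrightarrow0.\label{eq:van2}
\end{align}
\end{lemma}

\begin{proof}
Since $\Gamma\geq1$, estimate \eqref{eq:sum1} implies that $m_r/r\to0$ and $r\nu_r\to0$ almost everywhere. The claim for $A^r$ follows from \eqref{eq:sum2} and Lemma~\ref{lem:small}. Moreover $2\Tr F_r=\nabla|m_r|^2$, so
\[
|U^r_t|^2=|m_r(x)|^2+2\Tr A^r_t.
\]
This proves \eqref{eq:van1}. By \eqref{eq:drift}, we may apply \eqref{eq:maker} to $g_r=r|\cD G_r|$, which handles the first term in \eqref{eq:van2}.

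For the second term, fix a bounded $v$ and put $\Psi_r:=K_r-\bar v\cdot G_r$. These fields satisfy the hypothesis of Lemma~\ref{lem:small}, by \eqref{eq:sum2} and $\|G_r\|\leq\|H\|$. With $N=Tr^2$, the bounds \eqref{eq:square}, \eqref{eq:G} and \eqref{eq:drift} give
\[
\E_x\sum_{k<N}|G_r[k]|^2\leq\sum_{k<N}P^k\cD|H+\nabla v|^2(x)+4\E_x\sum_{k<N}\Psi_r[k]+\frac{4\|v\|_\infty}r\Theta_N(x).
\]
After division by $r^2$, the right-hand side tends to $T\|H+\nabla v\|^2$. Since $H\in\mathcal G^d$, this limit tends to zero along a suitable sequence of functions $v$.
\end{proof}

\subsection{Identification of the limit}

We recall a case of \cite[Theorem 2.2]{KP}. Let $(\Phi^n,Z^n)$ be adapted c\`adl\`ag processes that converge jointly in law to $(\Phi,Z)$ in the Skorokhod space. Suppose that $Z^n$ is a martingale plus a process of finite variation. Suppose also that, on each bounded interval, the quadratic variation of the first and the total variation of the second have expectations bounded in $n$. Then
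\begin{equation}\label{eq:KP}
\Big(\Phi^n,Z^n,\int_0^\cdot\Phi^n_{s-}\otimes\dif Z^n_s\Big)\Longrightarrow\Big(\Phi,Z,\int_0^\cdot\Phi_{s-}\otimes\dif Z_s\Big).
\end{equation}

\begin{proposition}\label{prop:limit}
For almost every $x$, $\bS^n_{0,\cdot}\Rightarrow\bB^{\Sigma,\Lambda}_{0,\cdot}$ in the Skorokhod space under $\bP_x$.
\end{proposition}

\begin{proof}
Choose $r=r_n\in\mD$ with $\sqrt n\leq r<2\sqrt n$. Set
\[
Y^{(n)}_t:=n^{-1/2}Y^r_{\lfloor nt\rfloor},\qquad U^{(n)}_t:=n^{-1/2}U^r_{\lfloor nt\rfloor}.
\]
Call a sequence of processes \emph{negligible} if it tends to zero locally uniformly in $\bP_x$-probability.

\medskip\noindent
\emph{Step 1: The slow part.}
By Birkhoff's theorem, $\bP_x$-almost surely,
\[
\frac1n\sum_{k<nt}\E_x(D_{k+1}\otimes D_{k+1}\mid\mathcal F_k)\longrightarrow t\Sigma.
\]
The same theorem, applied to $x\mapsto\E_x(|D_1|^2;|D_1|>L)$ for each integer $L$, gives the conditional Lindeberg condition. The martingale invariance principle \cite{He} then shows that $n^{-1/2}\sum_{k\leq nt}D_k\Rightarrow B_t$. By \eqref{eq:van2} and Doob's inequality, $n^{-1/2}\sum_{k<\lfloor nt\rfloor}G_r[k]$ is negligible. Thus $Y^{(n)}\Rightarrow B$, by \eqref{eq:incr}.

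\medskip\noindent
\emph{Step 2: Integrals against the slow part.}
By \eqref{eq:van1}, the processes $U^{(n)}$ and $n^{-1}A^r_{\lfloor nt\rfloor}$ are negligible. It follows that $n^{-1/2}S_{\lfloor nt\rfloor}-Y^{(n)}_t$ is negligible. So are the last two terms of \eqref{eq:dec2} on $[0,\lfloor nt\rfloor]$, divided by $n$.

By \eqref{eq:energy} and \eqref{eq:hopf}, we may apply \eqref{eq:KP} with $Z^n=Y^{(n)}$ and $\Phi^n=(Y^{(n)},U^{(n)})$. It shows that $n^{-1}J^r_{\lfloor nt\rfloor}$ is negligible and that
\[
\Big(Y^{(n)},\int_0^\cdot Y^{(n)}_{s-}\otimes\dif Y^{(n)}_s\Big)\Longrightarrow\Big(B,\int_0^\cdot B_s\otimes\dif B_s\Big).
\]

\medskip\noindent
\emph{Step 3: The cross-variation.}
From \eqref{eq:incr},
\[
\Big|\Delta V^r_k+\Big(D_{k+1}-\frac12H[k]\Big)\otimes H[k]\Big|\leq|G_r[k]|\,\big(|D_{k+1}|+|H[k]|+|G_r[k]|\big).
\]
By the Cauchy--Schwarz inequality, \eqref{eq:hopf} and \eqref{eq:van2}, the sum of the right-hand side over $k<nT$ has expectation $o(n)$. Birkhoff's theorem and \eqref{eq:matrices} therefore show that $n^{-1}V^r_{\lfloor nt\rfloor}+t\Lambda$ is negligible. Substituting the three steps into \eqref{eq:dec2} completes the proof.
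\end{proof}

\section{Oscillation estimates at all scales}\label{sec:var}

To count oscillations of size $r$, we use the decomposition at that same scale. Fix $N$ and write $\cN_\lambda$ for $\cN_{\lambda,N}$. For an ordinary sequence $Z$, define $\cN_\lambda(Z)$ in the same way, using $|Z_{s,t}|$.

\begin{lemma}\label{lem:count}
Let $Z$ be an adapted, square integrable sequence in a Euclidean space. For every $\lambda>0$,
\[
\E\,\cN_{3\lambda}(Z)\leq\E\sum_{k<N}\Big(\lambda^{-2}|\Delta Z_k|^2+\lambda^{-1}\big|\E(\Delta Z_k\mid\mathcal F_k)\big|\Big).
\]
\end{lemma}

\begin{proof}
Let $Z=Z_0+M+R$ be the Doob decomposition, with $M$ the martingale. Then $\cN_{3\lambda}(Z)\leq\cN_{2\lambda}(M)+\cN_\lambda(R)$, and $\lambda\cN_\lambda(R)\leq\sum_{k<N}|\Delta R_k|$.

Let $\theta_0=0$ and $\theta_{j+1}=\inf\{k>\theta_j:|M_{\theta_j,k}|>\lambda\}$. If $|M_{s,t}|>2\lambda$, then $(s,t]$ contains some $\theta_j$. By orthogonality of martingale increments,
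\[
\lambda^2\E\,\cN_{2\lambda}(M)\leq\E\sum_j|M_{\theta_j\wedge N,\theta_{j+1}\wedge N}|^2=\E|M_N|^2\leq\E\sum_{k<N}|\Delta Z_k|^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:count}
Estimate \eqref{eq:count} holds for almost every $x$.
\end{proposition}

\begin{proof}
Choose $r\in\mD$ with $8r\leq\lambda<16r$, and omit the superscript $r$.

\medskip\noindent
\emph{Step 1: Reduction to three ordinary sequences.}
Let $\theta_0=0$ and $\theta_{j+1}=\inf\{k>\theta_j:|Y_{\theta_j,k}|>3r\}$. At most $\cN_{3r}(Y)$ of these times lie in $(0,N]$. For $\theta_j\leq k<\theta_{j+1}$, put $\widehat Y_k:=Y_{\theta_j,k}$. This sequence is adapted and bounded by $3r$. Define
\[
\Xi_t:=\sum_{k<t}\widehat Y_k\otimes\Delta Y_k+J_t+\sum_{k<t}\widetilde F_r[k].
\]
Suppose that $(s,t]$ contains no $\theta_j$. Then $Y_{s,k}=\widehat Y_k-\widehat Y_s$ for $s\leq k\leq t$. In particular, $|Y_{s,t}|\leq6r$ and $|S_{s,t}|\leq8r$. By \eqref{eq:dec2} and \eqref{eq:quad},
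\[
\mS_{s,t}-\Xi_{s,t}+V_{s,t}=-\widehat Y_s\otimes Y_{s,t}-\big(w_r(X_t)-w_r(X_s)\big)+Y_{s,t}\otimes U_t-U_s\otimes S_{s,t}.
\]
The right-hand side has norm at most $(18+2+6+8)r^2$. If also $|\Xi_{s,t}|\leq3r^2$ and $|V_{s,t}|\leq r^2$, then $|\mS_{s,t}|\leq38r^2$, and so $|\bS_{s,t}|\leq8r\leq\lambda$. Consequently,
\begin{equation}\label{eq:three}
\cN_\lambda(\bS)\leq\cN_{3r}(Y)+\cN_{3r^2}(\Xi)+\cN_{r^2}(V).
\end{equation}

\medskip\noindent
\emph{Step 2: Estimates of the three counts.}
We claim that each term on the right of \eqref{eq:three} has expectation at most $Cr^{-2}(\Theta_N(x)+r^2)$. For $Y$, this follows from Lemmas~\ref{lem:count} and \ref{lem:energy}. For $V$, it follows from Lemma~\ref{lem:energy} and
\[
r^2\cN_{r^2}(V)\leq\sum_{k<N}|\Delta V_k|\leq\sum_{k<N}\big(|\Delta Y_k|^2+|\Delta U_k|^2\big).
\]
For $\Xi$, the variables $\widehat Y_k$ and $U_k$ are $\mathcal F_k$-measurable and bounded by $3r$ and $r$. The definition of $\Theta$ and \eqref{eq:drift} therefore give
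\begin{align*}
\E_x\big(|\Delta\Xi_k|^2\mid\mathcal F_k\big)&\leq50r^2\,\E_x\big(|\Delta Y_k|^2\mid\mathcal F_k\big)+2r^2\Theta(X_k),\\
\big|\E_x(\Delta\Xi_k\mid\mathcal F_k)\big|&\leq5r|\cD G_r(X_k)|+|\cD\widetilde F_r(X_k)|\leq6\Theta(X_k).
\end{align*}
Apply Lemma~\ref{lem:count} with $r^2$ in place of $\lambda$, and then Lemma~\ref{lem:energy}. This proves the claim, and \eqref{eq:count} follows.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\subsection{The rough path limit}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
In view of Propositions~\ref{prop:limit} and \ref{prop:count}, only Definition~\ref{def:conv}(b) remains. Fix $p>2$ and an integer $T$. Let $\Omega_{n,L}$ be the event that $|\bS_{s,t}|\leq L\sqrt n$ for all $s\leq t\leq nT$. By Proposition~\ref{prop:limit} and Chen's relation,
\[
\lim_{L\to\infty}\sup_n\bP_x(\Omega_{n,L}^c)=0.
\]
Given a partition, group its intervals according to the $\lambda\in\mD$ for which $\lambda<|\bS_{s,t}|\leq2\lambda$. On $\Omega_{n,L}$ this yields
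\[
\|\bS^n\|_{p,T}^p\leq n^{-p/2}\sum_{\lambda\in\mD,\ \lambda<L\sqrt n}(2\lambda)^p\,\cN_{\lambda,nT}(\bS).
\]
Since $p>2$, estimate \eqref{eq:count} gives
\[
\E_x\big(\|\bS^n\|_{p,T}^p;\Omega_{n,L}\big)\leq C_p\Big(L^{p-2}\,\frac{\Theta_{nT}(x)}n+L^p\Big).
\]
By \eqref{eq:hopf}, the right-hand side is bounded in $n$ outside a null set that does not depend on $p$, $T$ or $L$. Tightness follows.
\end{proof}

\subsection{Fast--slow systems}

We use two continuity results from rough path theory. In both, $\bZ^n$ converges to $\bB^{\Sigma,\Lambda}$ as a rough path and $\sigma\in C_b^3$.

\smallskip\noindent
{\bf(R1)} If $\bZ^n$ is a step path with its iterated sums, then the solutions of $\dif z=\sigma(z_-)\dif Z^n$ converge in law to the solution of \eqref{eq:sde}; see \cite{FZ}.

\smallskip\noindent
{\bf(R2)} If $\bZ^n$ is a continuous path of finite variation with its iterated integrals, and $\sigma^n\to\sigma$ in $C_b^3$, then the same holds for $\dif z=\sigma^n(z)\dif Z^n$; see \cite{FV,FH}.

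\smallskip
When $\Lambda=\Sigma/2$, equation \eqref{eq:sde} is the Stratonovich equation. The next lemma passes from sums to integrals.

\begin{lemma}\label{lem:interp}
Suppose that $\bS^n$ converges to $\bB^{\Sigma,\Lambda}$ as a rough path. Let $\zeta$ be a continuous path with $\zeta_k=S_k$ at integer times. Let $l_k<\infty$ be its length on $[k-1,k]$, and let $\alpha_k:=\int_{k-1}^k\zeta_{k-1,u}\otimes\dif\zeta_u$. Suppose that, almost surely, $n^{-1}\sum_{k\leq n}l_k^2$ has a finite limit and $n^{-1}\sum_{k\leq n}\alpha_k$ tends to a constant $\alpha$. Then $n^{-1/2}\zeta_{nt}$, with its iterated integrals, converges to $\bB^{\Sigma,\Lambda+\alpha}$ as a rough path.
\end{lemma}

\begin{proof}
Let $\bZ=(\zeta,Z^{(2)})$ be the lift of $\zeta$. For integers $j\leq k$, Chen's relation gives
\[
Z^{(2)}_{j,k}=\mS_{j,k}+\sum_{j<i\leq k}\alpha_i,\qquad|\alpha_i|\leq l_i^2.
\]
Also, $|\bZ_{s,t}|$ is at most the length of $\zeta$ on $[s,t]$, and $\max_{k\leq n}l_k=o(\sqrt n)$. These facts give Definition~\ref{def:conv}(a).

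Now split each interval of a partition into at most three pieces: one with integer endpoints, and two contained in unit intervals. The pieces inside $[k-1,k]$ contribute at most $l_k^p$ in total. Hence, for integer $T$,
\[
n^{-p/2}\|\bZ\|_{p,nT}^p\leq C_p\|\bS^n\|_{p,T}^p+C_p\Big(\frac1n\sum_{k\leq nT}l_k^2\Big)^{p/2}.
\]
This gives Definition~\ref{def:conv}(b).
\end{proof}

In our applications $\alpha=\E_\pi\alpha_1$. Since $\alpha_1+\alpha_1^*=\xi_1\otimes\xi_1$, identity \eqref{eq:GK} shows that
\begin{equation}\label{eq:strat}
\Lambda+\alpha=\Sigma/2\qquad\text{if }\Lambda\text{ and }\alpha\text{ are symmetric}.
\end{equation}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:slow}}]
Part (i) follows from Theorem~\ref{thm:main} and {\bf(R1)}.

For (ii), take $P=\mathrm e^{\cL}$, $\zeta_t=\int_0^tf(X_s)\dif s$ and $\xi_k=\zeta_{k-1,k}$. Then {\bf(A1)} holds and $b=\int_0^1\mathrm e^{t\cL}f\,\dif t$. Let $\varrho$ be the matrix of spectral measures of $f$ with respect to $-\cL$. We have
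\[
\big\langle(I-P)^{-1/2}b_i,(I-P)^{-1/2}b_j\big\rangle_\pi=\int_0^\infty\frac{1-\mathrm e^{-s}}{s^2}\,\varrho_{ij}(\dif s),
\]
and the integral converges by the hypothesis on $f$. Since $\|\nabla v\|^2=2\langle v,(I-P)v\rangle_\pi$, assumption {\bf(A2)} holds, and the integral equals $\frac12\int H_iH_j\,\dif Q$.

By reversibility, $\E_\pi(\xi_1\nabla v[0])=0$ for every bounded $v$, so $\E_\pi(\xi_1\otimes H[0])=0$. It follows that $\Lambda=\frac12\int H\otimes H\,\dif Q$. Moreover,
\[
\alpha=\E_\pi\alpha_1=\int_0^\infty\frac{s-1+\mathrm e^{-s}}{s^2}\,\varrho(\dif s).
\]
Both matrices are symmetric. By \eqref{eq:strat}, $\Sigma=2(\Lambda+\alpha)=2\int s^{-1}\varrho(\dif s)$, as stated. Finally, $\E_\pi l_1^2\leq\int|f|^2\dif\pi$, so Birkhoff's theorem verifies the hypotheses of Lemma~\ref{lem:interp}. That lemma, Theorem~\ref{thm:main} and {\bf(R2)} give (ii).
\end{proof}

\subsection{Random conductances}

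For percolation we use a theorem of Contreras, Martineau and Tassion \cite[Proposition 1.3]{CMT}. Consider supercritical bond percolation on a transitive graph of polynomial growth, and let $\mathsf B_k$ be the ball of radius $k$ around a fixed vertex. Let $\mathcal E_k$ be the event that an open path joins $\mathsf B_k$ to $\partial\mathsf B_{10k}$, and that at most one cluster of the configuration restricted to $\mathsf B_{5k}$ meets both $\mathsf B_{2k}$ and $\partial\mathsf B_{5k}$. Then
\begin{equation}\label{eq:CMT}
\mathbb P(\mathcal E_k^c)\leq\mathrm e^{-\sqrt k}\qquad\text{for all large }k.
\end{equation}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:rcm}}]
\emph{Step 1: Proof of (i).}
We have $\tau_h\tau_g=\tau_{gh}$ and $\omega(e,g)=(\tau_g\omega)(e,g^{-1})$. The substitution $\omega'=\tau_g\omega$ then shows that
\begin{equation}\label{eq:flip}
(X_0,X_1,\xi_1)\ \text{and}\ (X_1,X_0,-\xi_1)\ \text{have the same law under }\bP_\pi.
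\end{equation}
Thus $Q$ is symmetric. If $v$ is bounded and $Pv=v$, then $\|\nabla v\|=0$, so $g\mapsto v(\tau_g\omega)$ is constant on $\cC$. Since $\cC$ is the only infinite cluster, this constant is a shift invariant function of $\omega$. It is therefore deterministic, and {\bf(A1)} holds.

By {\bf(C)}, $\E_\pi|\xi_1|^2<\infty$. By \eqref{eq:flip}, $\int bv\,\dif\pi=-\frac12\E_\pi(\xi_1\nabla v[0])$, which gives {\bf(A2)}. Comparing with \eqref{eq:H}, we see that the components of $D_1=\xi_1+H[0]$ are orthogonal to $\mathcal G$. This proves the formula for $\Sigma$ in \eqref{eq:variational}. It also shows that $\Lambda=-\frac12\int H\otimes H\,\dif Q$ is symmetric, so the formula for $\Lambda$ follows from \eqref{eq:GK}. As $\pi$ is equivalent to $\mathbb P(\cdot\mid e\in\cC)$, Theorem~\ref{thm:main} gives the claim in discrete time.

The continuous-time walk is $W_{N(t)}$, where $N(t)$ counts its jumps. Its holding times are independent unit exponentials divided by $\mu(X_k)$. By Birkhoff's theorem,
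\[
\frac{N(t)}t\longrightarrow\Big(\int\mu^{-1}\dif\pi\Big)^{-1}=\mathbb E[\mu\mid e\in\cC]\qquad\text{almost surely}.
\]
A random time change gives Definition~\ref{def:conv}(a). Condition (b) persists because $p$-variation does not depend on the parametrization.

\medskip\noindent
\emph{Step 2: Proof of (ii).}
Let $\zeta$ be the piecewise linear interpolation of $S$, so that $l_k=|\xi_k|$ and $\alpha_k=\frac12\xi_k\otimes\xi_k$. Put $\eps=n^{-1/2}$ and $\zeta^n_t=\eps\zeta_{nt}$. By Lemma~\ref{lem:interp} and \eqref{eq:strat}, the lift of $\zeta^n$ converges to $\bB^{\Sigma,\Sigma/2}$. Let $z^n$ solve
\[
\dif z^n_t=\sigma^n(z^n_t)\,\dif\zeta^n_t,\qquad z^n_0=0,\qquad\sigma^n(z):=L^\eps(z)\,\eps^{-1}\delta_\eps.
\]
The time-one flow of the vector field $L^\eps(\cdot)y$ is right multiplication by $y$ in $(\fg,*_\eps)$. Hence
\[
z^n_{k/n}=\delta_\eps\xi_1*_\eps\cdots*_\eps\delta_\eps\xi_k=\delta_\eps W_k.
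\]
The coefficients $\sigma^n$ converge to $L^0(\cdot)\Pi$ locally uniformly, together with all derivatives. Multiply them by a smooth cutoff equal to one on a large ball, and apply {\bf(R2)}. Equation \eqref{eq:carnot} does not explode, since it is solved successively in $\fv_1,\fv_2,\dots$ by stochastic integration. We may therefore remove the cutoff, and (ii) follows.

\medskip\noindent
\emph{Step 3: Proof of (iii) under the moment condition.}
Let $\ell\neq0$ be orthogonal to $\fg_2$. We must show that $\ell\cdot\Sigma\ell>0$. The map $g\mapsto\ell\cdot g$ is a homomorphism and $\mG$ spans $\fg$, so $\ell\cdot s\neq0$ for some $s\in\mathcal S$. For bounded $v$, put
\[
\psi(\omega,g):=\ell\cdot g+v(\tau_g\omega)-v(\omega),\qquad
I(v):=\mathbb E\Big[\mathbf 1_{\{e\in\cC\}}\sum_g\omega(e,g)\psi(\omega,g)^2\Big].
\]
By \eqref{eq:variational}, it suffices to prove that $(\ell\cdot s)^2\leq CI(v)$ with $C$ independent of $v$. Under the moment condition, $\cC=\mG$. Stationarity and the Cauchy--Schwarz inequality give
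\[
(\ell\cdot s)^2=\big(\mathbb E\psi(\cdot,s)\big)^2\leq\mathbb E[1/\omega(e,s)]\,I(v).
\]

\medskip\noindent
\emph{Step 4: Proof of (iii) for percolation.}
We use the word metric, with balls centered at $e$. Let $\mathcal A(g)$ be the set of points of $\cC$ nearest to $g$. Let $R$ be the least radius such that all points of $\mathcal A(e)\cup\mathcal A(s)$ are joined by open paths inside $\mathsf B_R$.

Suppose that $\mathcal E_j$ occurs for all $j\geq k$, where $k\geq2$. The paths provided by $\mathcal E_j$ and $\mathcal E_{j+1}$ both cross from $\mathsf B_{2j}$ to $\partial\mathsf B_{5j}$, so they are connected. Hence $\cC$ meets $\mathsf B_k$, and $\mathcal A(e)\cup\mathcal A(s)\subset\mathsf B_{2k}$. The uniqueness in $\mathcal E_k$ now gives $R\leq5k$. By \eqref{eq:CMT}, the tail of $R$ decays faster than every power.

Let $\Phi(h):=\ell\cdot h+v(\tau_h\omega)$, and let $\Phi^\sharp(g)$ be the average of $\Phi$ over $\mathcal A(g)$. By left invariance, $\Phi^\sharp(g)=\ell\cdot g+v^\sharp(\tau_g\omega)$ for a function $v^\sharp$ with $|v^\sharp|\leq\|v\|_\infty+CR$. This function is integrable, so
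\[
\ell\cdot s=\mathbb E\big[\Phi^\sharp(s)-\Phi^\sharp(e)\big].
\]
The increment of $\Phi$ along an edge $(g,gs')$ is $\psi(\tau_g\omega,s')$. Summing along self-avoiding open paths in $\mathsf B_R$, we obtain
\[
|\Phi^\sharp(s)-\Phi^\sharp(e)|\leq\sum_{g\in\mathsf B_R}\chi(\tau_g\omega),\qquad
\chi(\omega):=\mathbf 1_{\{e\in\cC\}}\sum_{s'\in\mathcal S}\omega(e,s')|\psi(\omega,s')|.
\]
Since $\mathbb E\chi^2\leq|\mathcal S|\,I(v)$, the Cauchy--Schwarz inequality yields
\[
|\ell\cdot s|\leq\big(|\mathcal S|\,I(v)\big)^{1/2}\sum_{g\in\mG}\mathbb P(g\in\mathsf B_R)^{1/2}.
\]
The series converges because $\mG$ has polynomial growth, and it does not depend on $v$. This is the bound required in Step~3.
\end{proof}

\end{document}
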